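\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[left=2cm, right=2cm, bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
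\newcommand{\sT}{\mathsf{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\title[Non-uniqueness for the NLS in the energy space]{Non-uniqueness in the energy space for the deterministic and stochastic nonlinear Schr\"odinger equation on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation with a power $3<\alpha\le 5$, with or without conservative multiplicative noise. We show that every closed three-manifold carries a smooth metric for which a dense set of data in $H^1$ admits two martingale solutions with mutually singular laws. Without noise, these are two weak solutions which satisfy the energy inequality, and the equation has no continuous flow on $H^1$. Thus the range $\alpha\le3$ in the uniqueness theorems of Burq, G\'erard and Tzvetkov and of Brze\'zniak, Hornung and Weis is optimal.
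\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact three-dimensional riemannian manifold without boundary. We study the equation
\begin{equation}\label{NLS}
\left\{
\begin{aligned}
\df u(t)&=\big(\im\Delta_g u(t)-\im F(u(t))\big)\,\df t-\im\sum_{i=1}^\infty B_iu(t)\circ\df W_i(t),\qquad t>0,\\
u(0)&=u_0\in H^1(M),
\end{aligned}\right.
\end{equation}
where $F(u)=|u|^{\alpha-1}u$, the $W_i$ are independent real Brownian motions and the $B_i$ are bounded selfadjoint operators. The deterministic equation, $B_i=0$, is included. The energy is
\[
\en(u)=\frac12\norm{\nabla u}_{L^2}^2+\frac1{\alpha+1}\norm{u}_{L^{\alpha+1}}^{\alpha+1}.
\]
The problem is energy-subcritical for $\alpha<5$ and energy-critical for $\alpha=5$.

Brze\'zniak, Hornung and Weis \cite{BHW} constructed global martingale solutions of \eqref{NLS} for every metric and every subcritical power. For deterministic weak solutions with $\alpha\le5$, see also \cite{CLSZ}. Whether the datum determines the solution is known in the following situations.
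\begin{itemize}
\item If $\alpha\le3$, solutions are unique for every metric. This is due to Burq, G\'erard and Tzvetkov \cite{BGT04} for the deterministic cubic equation and to Brze\'zniak, Hornung and Weis \cite{BHW2} with noise.
\item If $\alpha>3$, the deterministic equation is well-posed in $H^1$ for special metrics. We refer to \cite{BGT05} for subquintic powers on $S^3$ and $S^2\times S^1$, to \cite{IP,PTW} for the quintic equation on $\mathbb T^3$ and $S^3$, and to \cite{Herr} for Zoll manifolds. Chen, Holmer and Shen \cite{CHS} recently proved that on $\mathbb T^3$ the quintic equation has only one weak solution in $L^\infty H^1$.
\end{itemize}
For a general metric and $\alpha>3$ the question has remained open. The instability results on spheres in \cite{BGT02} concern uniform continuity of the flow, and the non-unique solutions of Christ \cite{Christ} lie far below the energy space. Our aim is to show that uniqueness fails for every $\alpha\in(3,5]$.

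The proof has a linear and a nonlinear part. A wave of frequency $N$ obeys the Euclidean Strichartz estimates for a time $1/N$. Curvature assumptions extend this by a logarithm, up to the Ehrenfest time \cite{HS}. We construct a smooth metric which controls selected waves for much longer. For a sequence of frequencies $N=N_k$, a wave packet of size $N^{-1+o(1)}$ returns to a fixed point with period $N^{-1+o(1)}$, and it keeps its shape for a number of periods which is a power of $N$. To achieve this, we send the packet through a closed waveguide whose length depends on the binary digits of the frequency, in such a way that dispersion is cancelled.

If $\alpha>3$, the nonlinear effects of these returns add up in a time $\tau_k\to0$, even for small data in $H^1$. They are governed by a resonant equation on $\R^3$. We place at each frequency $N_k$ a wave, the pump, around which this equation is unstable. A small signal at frequency $N_{k+1}$ perturbs the pump at frequency $N_k$, which amplifies the perturbation into a new signal. Since $\sum_k\tau_k\log N_k<\infty$, a signal can arrive from infinite frequency. One solution carries this signal and the other does not.

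\begin{Theorem}\label{Main}
Let $M$ be a closed three-manifold and $3<\alpha\le5$. There are a smooth riemannian metric $g$ on $M$ and a dense set of $u_0\in H^1(M)$ with the following property. For every $T_0>0$ and all $(B_i)$ as in Assumption \ref{noise}, equation \eqref{NLS} has two martingale solutions on $[0,T_0]$ whose laws on $C([0,t],H^{-1}(M))$ are mutually singular for every $t\in(0,T_0]$. Both solutions conserve the $L^2$-norm and belong to $L^q(\Omega,L^\infty(0,T_0;H^1(M)))$ for all $q<\infty$.
\end{Theorem}

Both solutions are limits of the Galerkin scheme of \cite{BHW}, along two approximations of $u_0$. By the Yamada--Watanabe theorem \cite{Ondrejat}, pathwise uniqueness fails as well. Together with \cite{BHW2}, this shows that for $1<\alpha\le5$, uniqueness holds on all closed three-manifolds if and only if $\alpha\le3$. Without noise we obtain the following statement.

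\begin{Corollary}\label{Det}
Let $g$ and $u_0$ be as in Theorem \ref{Main} and let $B_i=0$.
\begin{itemize}
\item[a)] There are two weak solutions in $L^\infty(0,T_0;H^1(M))$ with datum $u_0$ which conserve the mass, satisfy $\en(u(t))\le\en(u(0))$ and differ on every interval $[0,t]$.
\item[b)] There are $s>1$ and two sequences of smooth data converging to $u_0$ in $H^s(M)$ such that, for every $t>0$, any corresponding weak solutions $u_n,\tilde u_n$ on $[0,t]$ with the energy inequality satisfy $\liminf_n\norm{u_n-\tilde u_n}_{C([0,t],L^2)}>0$.
\end{itemize}
\end{Corollary}

By b), the equation is not locally well-posed in $H^1(M)$, even for small data, in any class of solutions with the energy inequality. The metric depends on $\alpha$. We do not know whether the solutions in a) conserve the energy.

Several ingredients come from elsewhere. The waveguide is modelled on the grating compressors of optics \cite{Treacy}, and it computes its length by Barrington's theorem \cite{Barrington}. The resonant equation is of the type introduced by Faou, Germain and Hani \cite{FGH}. We find its instability with Herman's subharmonicity argument \cite{Herman} and follow the unstable mode as in Grenier \cite{Grenier}. Weak solutions are controlled by a relative energy, as in Struwe \cite{Struwe}. For the Navier--Stokes equations, non-uniqueness has been derived from instability in \cite{ABC} and from cascades starting at infinite frequency in \cite{CP,CDP}. The recent preprint \cite{HQSZ} also combines amplification at each scale with a quadratic transfer to the next one.

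Section 2 fixes the notion of solution and the scales. In Section 3 we construct the metric, and in Section 4 the approximate solution. Section 5 contains the a priori estimates, and Section 6 the proofs of the main results. Two lemmas on the resonant operator are proved in the appendix.

\section{Notation and Assumptions}

We fix $\alpha\in(3,5]$ and put $p=\alpha+1$, $c_0=(\alpha-3)/2$ and $\delta_0=\min\{1,\alpha-3\}$. We write $\dual{f}{f'}=\Real\int f\overline{f'}$ and $D=-\im\nabla$. The Euclidean Laplacian is $\Delta$. Derivatives of $F$ are real derivatives; note that $F\in C^3$. For dyadic $R\ge1$, the symbols $f_R$, $f_{\le R}$, $f_{>R}$ denote the smooth Littlewood--Paley pieces of $f$ with respect to $\sqrt{-\Delta_g}$. On $\R^3$ we use the Schwartz space $\cS$, the operator $H=-\Delta+|x|^2/4$ and the spaces $\Sigma^\mu$ with norm $|\psi|_\mu=\norm{H^{\mu/2}\psi}_{L^2}$, $\mu\in\R$.

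\subsection{Solutions}

\begin{Assumption}\label{noise}
The $B_i$ are selfadjoint on $L^2(M)$, and $\sum_i\norm{B_i}^2_{\mathcal L(X)}<\infty$ for $X=L^2(M)$, $H^1(M)$ and $L^p(M)$.
\end{Assumption}

This is the assumption of \cite{BHW}. It holds if $B_i$ is multiplication by a real function $e_i$ and $\sum_i(\norm{e_i}_{L^\infty}+\norm{\nabla e_i}_{L^3})^2<\infty$.

\begin{Definition}
A \emph{martingale solution} consists of a filtered probability space, independent Brownian motions $W_i$ and an adapted process $u$ with paths in $C([0,T_0],H^{-1})\cap C_w([0,T_0],H^1)$ which satisfies the It\^o form of \eqref{NLS} in $H^{-1}$.
\end{Definition}

\begin{Prop}\label{existence}
Let $u_0^{n}\to u_0$ in $H^1$. There are martingale solutions $u^n$ with data $u_0^n$ such that, uniformly in $n$ and for all $q<\infty$,
\begin{equation}\label{enineq}
\E\sup_{t\le T_0}\norm{u^n(t)}_{H^1}^q\lesssim_q1,\qquad \E\sup_{t'\le t}\big(\en(u^n(t'))-\en(u^n_0)\big)\lesssim t^{1/2}.
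\end{equation}
Along a subsequence, their laws converge weakly on $C([0,T_0],H^{-1})$ to the law of a martingale solution with datum $u_0$ which satisfies \eqref{enineq} and conserves the mass. If $B_i=0$, all these solutions are deterministic and satisfy the energy inequality.
\end{Prop}

\begin{proof}
This follows from the construction in \cite[Sections 5 and 6]{BHW}. There, It\^o's formula writes the energy of a Galerkin solution as its initial value plus a drift and a martingale. Their integrands are bounded by a multiple of the sum of mass and energy, all of whose moments are bounded. The Burkholder--Davis--Gundy inequality gives \eqref{enineq} for the Galerkin solutions. It passes to the limit by weak lower semicontinuity and Fatou's lemma.

The proofs of tightness and of the martingale property only use that the data converge in $H^1$. Since weak convergence of laws is metrizable, we get the second assertion by applying them to a diagonal sequence of Galerkin solutions. For $\alpha=5$ one omits $L^{p}((0,T_0)\times M)$ from the path space. It is needed only to pass to the limit in $F$. But a sequence which is bounded in $L^\infty H^1$ and converges in $C([0,T_0],H^{-1})$ converges in $L^\infty L^5$, so its image under $F$ converges in $L^\infty L^1$ and weakly in $L^2L^{6/5}$. Finally, if $B_i=0$, the Galerkin solutions are deterministic and conserve the energy.
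\end{proof}

\subsection{Strichartz estimates}
We use the Bernstein and Littlewood--Paley inequalities on $M$ and the following estimate from \cite[Proposition 2.9 and Lemma 3.4]{BGT04}. If $|I|\le1/R$ and $(\im\partial_t+\Delta_g)f=G+G'$ on $I$, then
\begin{equation}\label{str}
\norm{f_R}_{L^2(I,L^6)}\lesssim\norm{f_R(\inf I)}_{L^2}+\norm{G_R}_{L^1(I,L^2)}+\norm{G'_R}_{L^2(I,L^{6/5})}.
\end{equation}
Suppose that, on an interval of length $t$, we have $\norm{f_R}_{L^\infty H^1}\lesssim\eta$ and $\norm{f_R}_{L^2L^6}\lesssim R^{-1}(1+tR)^{1/2}\eta$. For free solutions, the second bound follows from the first by \eqref{str}. Then the inequalities of Bernstein and H\"older give
\begin{equation}\label{interp}
\norm{f_R}_{L^{\alpha-1}L^\infty}^{\alpha-1}+\frac{R^2}{\eta^2}\norm{f_R}^p_{L^p_{t,x}}\lesssim\big(tR^{c_0}+\min\{R^{c_0-1},tR^{c_0+1}\}\big)\eta^{\alpha-1}.
\end{equation}

\subsection{The scales}
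Let $\eps>0$ be small in terms of $\alpha$ and put $c=c_0-(\alpha-1)\eps$. In particular, we require $c>100\eps$ and $c(1-c)/3>5\eps/4$. For each \emph{level} $k$ we set
\[
w_k=e^{-k^2},\quad S_k=\lceil e^{k^{5/2}}\rceil,\quad \ell_k=\lceil e^k\rceil,\quad N_1=1,\quad N_{k+1}=N_k/w_k .
\]
Only large $k$ are used, and we usually drop the index $k$. Since $\log N\eqsim k^3$, we have $\ell=w^{-o(1)}$, $1/S=O(w^\infty)$ and $S=N^{o(1)}$. Moreover, $w_{k+1}=w^{1+o(1)}$. We choose periods $P_k$ inductively such that
\[
2PN/\ell-1\in[10w^{1/2},20w^{1/2}],\qquad P_k/P_{k+1}\in\N .
\]
This is possible because $P_k/P_{k+1}\eqsim1/w\gg w_{k+1}^{-1/2}$. Further, let
\begin{gather*}
K=wN,\qquad m=N^{-1-\eps},\qquad\fe=Nm,\qquad h=m^{p-2}K^{3p/2-5},\qquad\tau=P/h,\\
t_k=2\tau_k\log S_k,\qquad T_{k+1}=(\tau_k/\tau_{k+1})\log S_k .
\end{gather*}
Then $\tau=N^{-c}w^{-O(1)}$, $h=N^{c-1+o(1)}$ and $T=w^{-c+o(1)}$. The waves of level $k$ will have size $m$ in $L^2$ and $\fe$ in $H^1$, up to powers of $k$. The nonlinear effect of one return is $h$. We call $\sigma=t/\tau-\log S$ the \emph{slow time} and write $\sigma_n$ for its value at $t=nP$. The matching space-time norm is
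\[
\norm{f}_Y=m^{-2/p}\norm{f}_{L^p_{t,x}}.
\]

A quantity is \emph{negligible}, or $O(w^\infty)$, if it is $O(w^A)$ for every $A$. If it involves Schwartz functions or a norm $|\cdot|_{-\mu}$, we mean that for every $A$ there is $\mu$ such that the bound holds uniformly on bounded sets of $\Sigma^\mu$. We use $O(N^{-\infty})$ in the same way. In $w^{-C}$ and $k^C$, the exponent depends only on $\alpha$ and $\eps$ unless we indicate otherwise.

\section{Construction of the Metric}

The metric will be Euclidean on a ball around a point $0\in M$, the \emph{focus}. Let $\chi$ be a cutoff supported in this ball and equal to $1$ near $0$. Each level has a direction $\omega_k\in S^2$, and $\omega_k\to\omega_\infty$. We put
\[
J\psi(x)=K^{3/2}e^{\im N\omega_k\cdot x}\psi(Kx),\qquad\tilde J\psi=Q(\chi J\psi),\qquad\Omega=|\omega_k+wD|^2 .
\]
Here $Q$ is a smooth function of $\sqrt{-\Delta_g}/N$ which is supported in $[\frac12,2]$ and equals $1$ near $1$. We have
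\begin{equation}\label{galilei}
e^{\im t\Delta}J\psi(x)=K^{3/2}e^{\im(N\omega_k\cdot x-N^2t)}(e^{\im s\Delta}\psi)(X),\qquad s=K^2t,\quad X=K(x-2Nt\omega_k).
\end{equation}
Since $-\Delta J=N^2J\Omega$ and $\Omega=1+O(w)$ on $\cS$, the difference $\tilde J\psi-\chi J\psi$ is negligible in $L^2$, and $-\Delta_g\tilde J\psi=N^2\tilde J\Omega\psi+O(N^{-\infty})$. A sequence $(\psi_n)$ defines the \emph{pulse train}
\[
\sT[\psi](t)=m\chi\sum_n\mathbf 1_{I_n}(t)\,e^{\im(t-nP)\Delta}J\psi_n,\qquad I_n=\{|t-nP|\le S/K^2\}.
\]
We say that $\phi$ has the \emph{profile} $(\psi_n)$ on a time interval if, on that interval,
\[
\norm{\phi-\sT[\psi]}_Y\quad\text{and}\quad h\sum_n\big|m^{-1}\tilde J^*\phi(nP)-\psi_n\big|_{-\mu}^2\quad\text{are negligible.}
\]
A function $\psi(\sigma)$ is identified with the sequence $\psi(\sigma_n)$. Finally, let
\[
\sk(\sigma)=e^{-|\sigma|}+\tfrac14e^{-|\sigma-T|}+\tfrac14e^{-|\sigma+T|}=\int_\R e^{-\im\varpi\sigma}\,\frac{1+\frac12\cos T\varpi}{\pi(1+\varpi^2)}\,\df\varpi .
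\]
The rest of the paper uses only the following property of the metric.

\begin{Prop}\label{echo}
There is a smooth metric $g$ on $M$ such that, for every $A$ and $\psi\in\cS$, the wave $me^{\im t\Delta_g}\tilde J\psi$ has the profile $(\sk(nh)\psi)_n$ on $\{|t|\le w^{-A}\tau\}$.
\end{Prop}

The notation introduced from here to the end of the section is local to it.

\subsection{The waveguides}
We embed $(\R/\Z)^2\times(-1,1)$ in $M$, with coordinates $(z,\varphi,r)$. For $|r|<1/2$ we consider metrics
\begin{equation}\label{metric}
(1+\sn)^2\df z^2+(\df\varphi-\sv\,\df z)^2+(\df r-\sv_1\df z)^2,
\end{equation}
extended smoothly to $M$. Put $X=\partial_z+\sv\partial_\varphi+\sv_1\partial_r$. Then $(1+\sn)^{-1}X$, $\partial_\varphi$, $\partial_r$ is an orthonormal frame.

The $k$-th \emph{layer} is $\{|r-1/k|\le\rho_k\}$, where $\rho_k=1/(10k^2)$. Let $\chi_k(r)$ be standard cutoffs for the layers, with disjoint supports. Fix a smooth function $0\le\sv_*(\varphi)\le1$ which equals $1$ near $0$ and vanishes on $[\frac14,\frac34]$. We set
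\[
\sv=\sv_*+\sum_k\epsilon_k\chi_k(1-\sv_*),\qquad\sv_1=\sum_k\epsilon_k\chi_k\,(\log\bb_k)'(\varphi)\,(r-1/k).
\]
Here $\epsilon_k\eqsim1/\ell$ is determined by $\int_0^1\df\varphi/\sv=\ell$ in the layer, and $\bb_k>0$ equals $1$ outside $[\frac14,\frac34]$. In the layer, $X$ has the first integrals
\[
y=(r-1/k)/\bb(\varphi),\qquad\varsigma=z-\int_0^\varphi\df\varphi'/\sv \pmod 1 .
\]
We call $\{|\varsigma|<1/4\}$ the \emph{beam}. On it we lift $z$ to a real variable, which increases by $\ell$ during one circuit. In the coordinates $(z,y,\varsigma)$ we have $X=\partial_z$.

\emph{The lens.} Near $z=\varphi=r=0$ we take $\sn=0$, so the metric is $\df z^2+\df r^2+\df\varsigma^2$. We modify it in a fixed small box around this point. Let $\omega(r,\varsigma)$ be a diffeomorphism from a small disc onto a spherical cap around the $z$-axis. Choose a smooth map from a cylinder over this disc into the box which is the identity near both ends, equals $z\omega(r,\varsigma)$ for small $|z|$, and is an embedding for $z\ne0$. Thus a piece of the cylinder is replaced by a double cone, with half a twist on one side. We give the box a metric which is Euclidean near the vertex, unchanged near the boundary, and of the form $\df z^2+g_z$ on the image, where $g_z$ is a metric on the disc. It is obtained by interpolating $g_z$ and extending. The vertex is the focus, and $\omega_k=\omega(1/k,0)$. Each beam passes the focus once per circuit.

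\emph{Masks and necks.} Let $\Xi=S^{15}$ and $\bb_*=\rho_k/(C_*\Xi)$ with a large constant $C_*$. Divide $[\frac14,\frac34]$ into $n_*\le\exp(C\log^2k)$ equal intervals. On the first, $\log\bb$ decreases to $\log\bb_*$ along a rescaled fixed step function, and on the last it returns to $0$. Each of the others contains one of the following two elements.

In a \emph{neck}, $\log(\bb_*/\bb)$ is a multiple of a rescaled fixed bump function. We choose the multiple such that $\int\chi_*\,\df\varphi/(\sv\bb^2)=N$, where $\chi_*$ is a cutoff in the interval which equals $1$ on the support of the bump. Then $\bb\ge N^{-1/2}$.

In a \emph{mask}, $\bb=\bb_*$ and $\sn=\vartheta'(z-z_0)\vartheta_1(\varsigma)\phi(y)$. Here $\vartheta$ is a fixed smooth step from $0$ to $1$ on $[0,1]$, and $\vartheta_1$ is a fixed cutoff in the beam, equal to $1$ near $0$. Elsewhere $\sn=0$. The function $\phi$ is supported in $|y|\le C_*\Xi$ and is of one of three types:
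\begin{itemize}
\item[i)] $\phi$ and all its derivatives are $O(N^{-1+o(1)})$;
\item[ii)] $\phi$ and all its derivatives are $O(N^{-c/3+o(1)})$;
\item[iii)] $\phi=a\phi_0(y/\Xi)$ with a fixed $\phi_0$ and $0\le a\lesssim\ell w^{1/2}$.
\end{itemize}
For each $q$, the contributions of the $k$-th layer to $\sv$, $\sv_1$ and $\sn$ are bounded in $C^q$ by
\[
\ell^{-1}(kn_*)^{C(q)}+N^{-c/3+o(1)}+\ell^{C(q)}w^{1/2}.
\]
This is summable in $k$, so $g$ is smooth.

We call $f(y,\varsigma)$ \emph{tame} if it is supported in $|\varsigma|\le w^{1/4}$ and all its Schwartz seminorms are at most $N^{o(1)}$. A tame function is \emph{confined} if it and its Fourier transform in $y$ are $O(N^{-\infty})$ outside $[-20\Xi,20\Xi]$. In this section, all cutoffs in $y$ and in the dual variable are taken from a Gevrey class, so that their Fourier transforms decay like $\exp(-|\xi|^{1/2})$ before rescaling. Let $\lambda\in[N/2,2N]$ and $\kappa=\lambda/N$.

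\begin{Lemma}\label{transport}
Let a mask act by $f\mapsto e^{\im\lambda\phi}f$ and a neck by $f\mapsto e^{\im\partial_y^2/(2\kappa)}f$. Apply the elements of the layer successively to a tame $f$. Suppose that, up to $O(N^{-\infty})$ at each step, all resulting functions are tame and supported in $|y|\le C_*\Xi/2$, also within the necks, that the first and last are supported in $|y|\le w^{1/4}$, and that masks of types \textup{ii), iii)} are locally constant on the support of the function they act on.

Then there is a function $u=e^{\im\lambda z}(\sv\bb)^{-1/2}f_z(y,\varsigma)$ on the beam outside the lens, with $f_z$ passing through these functions, such that $\norm{(\Delta_g+\lambda^2)u}_{L^2}\le N^{o(1)}$.
\end{Lemma}

\begin{proof}
The divergence of $X$ with respect to $\df z\,\df\varphi\,\df r$ is $X\log(\sv\bb)$. Also, $\partial_r=\bb^{-1}\partial_y$. At fixed $z$ and $r$, the derivative $\partial_\varphi$ only produces the operators $(\log\bb)'y\partial_y$ and $\sv^{-1}\partial_\varsigma$ and derivatives of the coefficients, which cost $N^{o(1)}$. Where $\sn=0$, we therefore have
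\[
(\Delta_g+\lambda^2)u=e^{\im\lambda z}(\sv\bb)^{-1/2}\big(2\im\lambda Xf_z+\bb^{-2}\partial_y^2f_z+O(N^{o(1)})\big).
\]
In a neck we take $f_z=\exp\big(\frac{\im}{2\lambda}\int^\varphi\frac{\chi_*}{\sv\bb^2}\,\partial_y^2\big)f$. The first two terms cancel where $\chi_*=1$, and everywhere else $\bb^{-2}\le N^{o(1)}$. In a mask we take $f_z=e^{\im\lambda\vartheta(z-z_0)\phi}f$. Then $(1+\sn)^{-1}X(z+\vartheta\phi)=1$, so the terms of order $\lambda^2$ and $\lambda$ vanish. By assumption, the derivatives of $f_z$ in $y$ and $\varsigma$ are tame. Mismatches of size $O(N^{-\infty})$ are removed by cutoffs.
\end{proof}

\subsection{A delay which depends on the frequency}
Let $\sd=N^{c/3}$, $j=\lfloor S^4\kappa\rfloor$ and $\kappa_j=j/S^4$. We call $\lambda$ \emph{good} if
\[
|\kappa-1|\le2w^{1/2},\qquad\operatorname{dist}(S^4\kappa,\Z)\ge1/S,\qquad\operatorname{dist}(2^{-i}\lambda/\sd,\Z)\ge1/S\quad\text{for }1\le2^i\le2N/\sd .
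\]
Let $\mathsf p$ be a $1$-periodic cutoff which vanishes within $1/S$ of $\Z$ and equals $1$ at distance at least $3/S$. For tame $f$ supported in $|y|\lesssim w^{1/2}$, we define $f^\flat$ by mollifying in $y$ at scale $1/S$ and multiplying by $\mathsf p(S^4y)$. Up to $O(N^{-\infty})$, its $y$-frequencies are at most $S^7$.

\begin{Lemma}\label{gates}
Let real numbers $|\varpi_j|\le S$ be given. There are a function $L(\lambda)=2P\lambda+O(P\sd)$ with
\begin{equation}\label{chirp}
\lambda L(\lambda)\in P\lambda^2+\pi+2\pi\Z+O(P\sd^2)
\end{equation}
and a sequence of at most $\exp(C\log^2k)$ elements with the following property. For every good $\lambda$ and every $f^\flat$, Lemma \ref{transport} applies, and the final function is
\[
\exp\big(\im\lambda(L(\lambda)-\ell)-\im h\varpi_j\kappa/\kappa_j\big)f^\flat .
\]
The values of the masks of type \textup{iii)} on the supports add up to $L(\lambda)-\ell$.
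\end{Lemma}

\begin{proof}
All identities in this proof hold up to $O(N^{-\infty})$.

\emph{Step 1: Fourier multipliers.} A neck between two masks $-y^2/(2N)$ acts as
\[
\mathcal Ff(y)=\Big(\frac{\kappa}{2\pi\im}\Big)^{1/2}\int e^{-\im\kappa yy'}f(y')\,\df y',
\]
and $\mathcal F^8=1$. If $f$ is confined, the intermediate functions are supported in $|y|\lesssim\Xi$, by non-stationary phase with Gevrey cutoffs. This fixes $C_*$. Put $\xi=D_y/\kappa$. With a bounded number of elements we can thus apply $e^{\im\kappa\phi(y)}$ and $e^{\im\kappa\phi(\xi)}$ whenever all derivatives of $\phi$ are $N^{o(1)}$. In particular, given finitely many sets at mutual distance at least $1$, we can translate in $y$ by an amount which depends on the set containing the $\xi$-support. To do so, take $\phi(\xi)$ linear on each set. The translation does not depend on $\kappa$. All functions below are confined.

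\emph{Step 2: Reading $j$.} Let $x_0$ be a zero of the Bessel function $\mathrm J_0$, let $n=\lfloor k^{3/2}\rfloor$, and expand
\[
\exp\Big(\im\kappa x_0\sum_{i=1}^n\cos(2\pi k^{4i}y)\Big)=\sum_{q\in\Z}c_qe^{2\pi\im qy}.
\]
The Fourier coefficients of each of the $n$ factors decay exponentially. Hence the terms in which some factor contributes a harmonic of order at least $k^4$ add up to $O(C^ne^{-k^4})=O(N^{-\infty})$. All other terms have $|q|\le nk^{4n+4}\le w^{-1/4}$. Only one of them has $q=0$, namely $\mathrm J_0(\kappa x_0)^n=O((Cw^{1/2})^n)=O(N^{-\infty})$.

We multiply $f^\flat$ by this function, evaluated at $S^{13}y$. The $\xi$-support of the product lies within $2S^7$ of the points $2\pi qS^{13}/\kappa$ with $1\le|q|\le w^{-1/4}$. For good frequencies with different $j$, these sets are at distance at least $S^8$. Indeed, different $q$ are separated because $|\kappa-1|\le2w^{1/2}$, and equal $q$ are separated because the values of $\kappa$ differ by at least $2S^{-5}$. So we can translate by $j$ and then remove the $1$-periodic factor. The result is $f^\flat(y-j)$. A mask of type i) now multiplies it by $\exp(-\im h\varpi_j\kappa/\kappa_j)$.

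\emph{Step 3: Reading a digit.} We say that $f^\flat(y-j-q\Xi)$ is on \emph{rail} $q\in\{0,\dots,9\}$. The $i$-th binary digit of $\lfloor\lambda/\sd\rfloor$ is $1$ if and only if
\[
\theta=2^{-i}\pi\lambda/\sd\bmod2\pi\quad\text{lies in }(\pi,2\pi).
\]
Near each integer $y_0$, apply the staircase mask $2^{-i}\pi\sd^{-1}\lfloor S^4(y-y_0)\rfloor$, smoothed where $\mathsf p(S^4y)=0$. It is of type ii). We have
\[
e^{\im\theta\lfloor x\rfloor}\mathsf p(x)=e^{\im\theta x}\cdot e^{-\im\theta(x-\lfloor x\rfloor)}\mathsf p(x),
\]
and the last product is periodic with harmonics of order at most $S^2$. On the new $\xi$-support we therefore have $|\xi|\le S^7$ and $\kappa_j\xi/S^4\in\theta+2\pi\Z+O(S^{-2})$. Next, multiply by $e^{\im\kappa jS^8(y-y_0)}$ near each $y_0\in j+\Xi\Z$. Since $\operatorname{dist}(\theta,\pi\Z)\ge1/S$, the $\xi$-support now determines both $j$ and the digit. We translate by $5\Xi$ if the digit is $1$ and remove the two masks, which commute with this translation. The net effect is to move from rail $q\le4$ to rail $q+5$ if the digit is $1$, and to do nothing otherwise.

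We can also perform any fixed permutation $\pi_*$ of the ten rails. Multiply by $e^{\im\kappa q\Xi(y-q\Xi)}$ near rail $q$, translate by $(\pi_*(q)-q)\Xi$ where $\xi$ is near $q\Xi$, and remove the translated phase near rail $\pi_*(q)$. Conjugating this with the conditional move, we can apply one of two prescribed permutations of the rails $0,\dots,4$, according to the value of a digit. No phase is left over.

\emph{Step 4: The computation.} Let $\lambda_0=\sd\lfloor\lambda/\sd\rfloor$. Define $L(\lambda)$ by evaluating
\[
2P\lambda_0+\lambda_0^{-1}\big((\pi-P\lambda_0^2)\bmod2\pi\big)
\]
in binary arithmetic with precision $N^{-3}$. A wrong choice of the representative by $2\pi$ is harmless. Then \eqref{chirp} holds, and $0<L-\ell\lesssim\ell w^{1/2}$ by the choice of $P$. The evaluation takes a bounded number of arithmetic operations on numbers with $O(\log N)$ digits. So each digit of $L-\ell$ is computed from the digits of $\lfloor\lambda/\sd\rfloor$ by a Boolean circuit with fan-in two and depth $O((\log\log N)^2)=O(\log^2k)$; see \cite{BCH}.

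Barrington's theorem \cite{Barrington} converts a circuit of depth $d$ into a sequence of at most $4^d$ instructions. Each instruction selects one of two permutations of five points according to one input digit. The product is the identity if the output is $0$, and a fixed five-cycle otherwise. For each digit of $L-\ell$, we run this sequence by Step 3, starting on rail $0$. We then apply a mask of type iii) which vanishes on rail $0$ and equals the place value of the digit on rails $1,\dots,4$, and run the inverse sequence. Finally, we reverse the translation of Step 2.
\end{proof}

\subsection{Proof of Proposition \ref{echo}}
We take the metric given by Lemma \ref{gates} in every layer. The $\varpi_j$ are chosen in Step 4. By \eqref{interp}, on the time interval in question,
\begin{equation}\label{freeY}
\norm{me^{\im t\Delta_g}Qf}_Y\lesssim w^{-C(A)}\norm f_{L^2}.
\end{equation}
We may therefore assume that $\hat\psi$ is supported in $|\xi|\le w^{-1/2}$.

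\emph{Step 1: Quasimodes.} For $l\in\N$ put $\lambda_l^0=(2\pi l/P)^{1/2}$. We keep those $l$ for which all numbers within distance $1$ of $\lambda_l^0$ are good. This discards $O(PN^2S^{-1}\log N)$ of the relevant integers. We define $\lambda_l=\lambda_l^0+O(hS)$ by
\begin{equation}\label{eigen}
P\lambda_l^2=2\pi l+h\varpi_j\lambda_l/(N\kappa_j).
\end{equation}
Let $\sH_\lambda[a](x)=\int_{S^2}e^{\im\lambda\omega\cdot x}a(\omega)\,\df\omega$, which solves $(\Delta+\lambda^2)\sH_\lambda[a]=0$. If $a$ is tame and supported near $\omega_k$, stationary phase gives
\[
\frac\lambda{2\pi}\sH_\lambda[a](z\omega)=\frac{e^{\im\lambda z}}{\im z}\Big(a(\omega)+O\big(N^{o(1)}/|Nz|\big)\Big)
\]
for both signs of $z$ and $\omega$ in the hemisphere around $\omega_\infty$. The expansion may be differentiated. In the rest of the lens we continue this function as $e^{\im\lambda z}(\det g_z)^{-1/4}f(r,\varsigma)$, with an error $N^{o(1)}$ in the equation. Here $f$ is a fixed smooth multiple of $a\circ\omega$. We write $a^\flat$ for the density corresponding to $f^\flat$.

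Lemmas \ref{transport} and \ref{gates} continue the function around the beam. For $\lambda=\lambda_l$, it returns with the correct phase up to $O(P\sd^2)$, by \eqref{chirp} and \eqref{eigen}. The term $\pi$ accounts for the sign of $z$. Gluing with fixed cutoffs, we obtain $e_l[a]$ which equals $\frac{\lambda_l}{2\pi}\sH_{\lambda_l}[a^\flat]$ on a ball $\mathbb B\supset\operatorname{supp}\chi$ and satisfies
\begin{equation}\label{quasi}
\begin{gathered}
\norm{(\Delta_g+\lambda_l^2)e_l}_{L^2}\le N^{2c/3+o(1)},\qquad\norm{e_l}_{L^p(M\setminus\mathbb B)}^p\le N^{(p-2)/4+o(1)},\\
\norm{e_l}_{L^2}^2=2P\lambda_l\norm{a^\flat}_{L^2}^2+O(N^{-c/3+o(1)}).
\end{gathered}
\end{equation}
The second bound uses $\bb\ge N^{-1/2}$. For the third, note that the mass per unit length of the beam is $\norm{a^\flat}^2_{L^2}$, and that the volume factor $1+\sn$ adds the length $L-\ell+O(N^{-c/3+o(1)})$.

\emph{Step 2: Superposition.} Let $a_l(\omega)=\widehat{J\psi}(\lambda_l^0\omega)$, so that $K^{3/2}a_l$ is tame. Summing over the retained $l$, we put
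\[
\Upsilon(t)=\frac1{4\pi P}\sum_le^{-\im\lambda_l^2t}e_l[a_l].
\]
This sum has $N^{1+o(1)}$ terms, each of which is $N^{-1/2+o(1)}$ times a function as in \eqref{quasi}. We have $|\lambda_l^2-\lambda_{l'}^2|\gtrsim|l-l'|/P$. By selfadjointness, the corresponding functions in \eqref{quasi} have scalar product $O(N^{-1/3+o(1)}/|l-l'|)$. Hence $\norm{\Upsilon(0)}_{L^2}^2$ is, up to a negligible error, the Riemann sum
\[
(2\pi)^{-3}\sum_l\frac{\pi\lambda_l^0}{P}\norm{a_l}_{L^2}^2=\norm\psi_{L^2}^2+O(w^\infty).
\]
The same holds for $\dual{\Upsilon(0)}{\chi J\psi}$, by the formula for $e_l$ in $\mathbb B$. So $\Upsilon(0)-\chi J\psi$ is negligible in $L^2$.

By almost orthogonality in time, $(\im\partial_t+\Delta_g)\Upsilon$ has $L^1L^2$-norm at most $\tau N^{2c/3+o(1)}=N^{-c/3+o(1)}$. By \eqref{freeY}, $m(Q\Upsilon-e^{\im t\Delta_g}\tilde J\psi)$ is negligible in $Y$. The first bound in \eqref{quasi} also gives $\norm{(1-Q)\Upsilon}_{H^1}\le N^{1/6+o(1)}$. Since $m^{p-2}\tau=N^{4-3p/2+o(1)}$ and $p>4$, the function $m(1-Q)\Upsilon$ is negligible in $Y$ too.

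\emph{Step 3: $L^p$-bounds.} A sum of $n$ exponentials with frequencies separated by $1/P$ has $L^p$-mean over a period $O(n^{1/2-1/p})$ times the $\ell^2$-norm of its coefficients. With Minkowski's inequality and \eqref{quasi}, the contribution of $M\setminus\mathbb B$ to $\norm{m\Upsilon}_Y^p$ is therefore at most
\[
N^{4-3p/2+o(1)}N^{(p-2)/2}N^{(p-2)/4}\le N^{-1/2+o(1)}.
\]
In $\mathbb B$ we use the Stein--Tomas inequality $\norm{\sH_\lambda[a]}_{L^p(\R^3)}\lesssim\lambda^{-3/p}\norm a_{L^2}$, valid for $p\ge4$. For arbitrary densities $a'_l$ and a sum of $n$ terms, it gives over one period
\begin{equation}\label{ST}
\Big\Vert\frac{mN}P\sum_le^{-2\pi\im lt/P}\sH_{\lambda^0_l}[a'_l]\Big\Vert_Y^p\lesssim hw^{-C}\Big(\frac n{PN^2}\Big)^{p/2-1}\Big(\frac NP\sum_l\norm{a'_l}_{L^2}^2\Big)^{p/2}.
\end{equation}
Consider the period $|t-nP|\le P/2$. By \eqref{ST}, the following changes in $\mathbb B$ are negligible in total. We replace $a_l^\flat$ by $a_l$ and restore the discarded $l$. We replace $\lambda_l$ by $\lambda_l^0$ in $\lambda_l\sH_{\lambda_l}$, and $e^{-\im\lambda_l^2t}$ by $e^{-2\pi\im lt/P}e^{-\im\varpi_jnh}$. For the last two changes, expand the quotients in power series in $x$ and $t-nP$. Their phases are $O(hS+w^{-A}S^{-3})$. What remains of $\Upsilon$ is
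\[
\sum_je^{-\im\varpi_jnh}\Upsilon_j,\qquad\Upsilon_j=\sum_{l:\ \lfloor S^4\lambda_l^0/N\rfloor=j}\frac{\lambda_l^0}{8\pi^2P}\,e^{-2\pi\im lt/P}\sH_{\lambda_l^0}[a_l].
\]

\emph{Step 4: Choice of $\varpi_j$.} The $\Upsilon_j$ do not depend on the metric. Take independent $\varpi_j$ whose law is the normalized restriction to $[-S,S]$ of the density in the definition of $\sk$. Then $\E e^{-\im\varpi_j\sigma}=\sk(\sigma)+O(1/S)$. Each $\Upsilon_j$ has $O(PN^2S^{-4})$ terms. By the Marcinkiewicz--Zygmund inequality and \eqref{ST}, on $|t|\le S\tau$,
\[
\E\Big\Vert m\sum_j\big(e^{-\im\varpi_jnh}-\E e^{-\im\varpi_jnh}\big)\Upsilon_j\Big\Vert_Y^p\lesssim w^{-C}S^{-3}|\psi|_\mu^p .
\]
Summing over the Hermite basis with polynomially decaying weights, we find one choice of $(\varpi_j)$ for which this norm is negligible for all $\psi$. We fix it.

Poisson summation gives $\sum_j\Upsilon_j=\sum_{n'}e^{\im(t-n'P)\Delta}J\psi$. By the dispersive estimate, the terms with $n'\ne n$ are negligible in $\mathbb B$, and so is the term $n'=n$ for $t\notin I_n$. This proves the bound in $Y$.

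It remains to check the second condition in the definition of a profile. The number $\dual{e^{\im t\Delta_g}\tilde J\psi}{e^{\im(t-nP)\Delta_g}\tilde J\psi'}$ does not depend on $t$. We average it over $|t-nP|\le K^{-2}$. There, the second factor equals $\chi e^{\im(t-nP)\Delta}J\psi'$ up to a negligible error in $L^2$. By H\"older's inequality, the deviation from $\sk(nh)\dual\psi{\psi'}$ is at most $Ch^{-1/p}|\psi'|_\mu$ times the $Y$-norm of the error on this interval, plus a negligible term. Summation over $n$ completes the proof. \qed

\section{The Approximate Solution}

\subsection{The resonant operator}
For functions on $\R^3$ let
\[
\cT(\psi)=\int_\R e^{-\im s\Delta}F(e^{\im s\Delta}\psi)\,\df s .
\]
This is the gradient of $\frac1p\norm{e^{\im s\Delta}\psi}^p_{L^p(\R^4)}$, which is invariant under $e^{\im a\Omega}$, $a\in\R$. Hence $\dual{\cT(\psi)}{\im\Omega\psi}=0$. Differentiating this identity, we get
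\begin{equation}\label{noether}
\dual{\cT'(\psi)\zeta}{\im\Omega\psi}=-\dual{\cT(\psi)}{\im\Omega\zeta},\qquad\tfrac12\dual{\cT''(\psi)(\zeta,\zeta)}{\im\Omega\psi}=-\dual{\cT'(\psi)\zeta}{\im\Omega\zeta}.
\end{equation}
By a \emph{Gaussian} we mean a complex multiple of a translate of $e^{-|x|^2/4}$. The next two lemmas are proved in the appendix.

\begin{Lemma}\label{unstable}
If $v$ is a Gaussian, then $\cT(v)\in\cS$, and $\cT'(v)$ maps $\Sigma^\mu$ to $\Sigma^{\mu+\delta}$ for some $\delta>0$ and all $\mu$. There are a Gaussian $v_1$ and $\nu\in\R$ such that the real linear operator
\[
\cL=-1+\im\nu-\im\cT'(v_1)
\]
has spectrum in the open right half plane.
\end{Lemma}

\begin{Lemma}\label{form}
Let $v$ be a Gaussian, $\delta>0$ and $\mu\ge0$. For large $k$, all $\Psi=av$ with $|a|\le1$ and all $\zeta\in H^1(\R^3)$,
\[
|\dual{\cT''(\Psi)(\zeta,\zeta)}{\im\Omega\Psi}|\le\delta\norm{(\omega_k+wD)\zeta}_{L^2}^2+C(v,\delta,\mu)|\zeta|_{-\mu}^2 .
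\]
\end{Lemma}

Apart from $-1\pm\im\nu$, the spectrum of $\cL$ consists of isolated eigenvalues of finite multiplicity. By the smoothing property, the generalized eigenvectors of $\cL$ and of its adjoint lie in $\cS$. Let $\gamma>0$ be the largest real part, $E\subset\cS$ the corresponding finite-dimensional real spectral subspace, and $\Pi$ the spectral projection. There is $\gamma'\in(0,\gamma)$ such that, on every $\Sigma^\mu$,
\begin{equation}\label{split}
\norm{e^{\sigma\cL}\Pi}\lesssim(1+|\sigma|)^Ce^{\gamma\sigma}\quad(\sigma\in\R),\qquad\norm{e^{\sigma\cL}(1-\Pi)}\lesssim e^{\gamma'\sigma}\quad(\sigma\ge0).
\end{equation}

\subsection{Pumps and signals}
Let $1\ll A_1\ll A_2$ be constants, to be fixed in Section 6. We put
\[
b=w^{A_1},\qquad\theta=w^{A_2},\qquad\fj^2=b^{\alpha-3/2}\theta^2 .
\]
The signal will have size $\theta$ and the remainder size $\fj$. Each level has two parameters: an integer $5\le\Lambda\lesssim k^2$ and a vector $\xi\in E$ with $|\xi|\lesssim\theta$. The \emph{pump} is
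\[
\Psi(\sigma)=b\,\chi_0(\sigma)v_0+\chi_1(\sigma)e^{-\im\nu\sigma}v_1 .
\]
Here $v_0$ is a Gaussian chosen in Lemma \ref{kick}. The cutoff $\chi_0$ is supported in $[-1,1]$ and equals $1$ near $0$. The cutoff $\chi_1$ equals $1$ on $[3,\Lambda]$ and has fixed smooth ramps on $[2,3]$ and $[\Lambda,\Lambda+1]$. The weak first part of the pump receives a signal and the second part amplifies it.

Consider the solution of
\begin{equation}\label{lin}
\zeta'=-\zeta-\im\cT'(\Psi)\zeta
\end{equation}
which equals $e^{-\im\nu\sigma}e^{(\sigma-\Lambda)\cL}\xi$ on $[3,\Lambda]$. The \emph{signal} $z$ is this solution multiplied by a fixed smooth step from $0$ to $1$ on $[3,4]$. Thus $z'+z$ is supported in $[3,\Lambda+1]$. With $\mathsf e(\sigma)=e^{-|\sigma|}$, the \emph{echo} of the signal is $\tilde z=\frac14\mathsf e*(z'+z)$. Uniformly in $\Lambda$ and for each $\mu\ge0$,
\begin{equation}\label{echosize}
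\int|\tilde z|_\mu^2\,\df\sigma\eqsim|\xi|^2 .
\end{equation}
The upper bound follows from \eqref{split}. For the lower bound, note that $2(1-\partial_\sigma^2)\tilde z=z'+z$, and that the restriction of this function to $[\Lambda-1,\Lambda]$ determines $\xi$.

For $G\colon\R\to\cS$ with compact support, we define
\[
\cW[G](t)=mh\sum_ne^{\im(t-nP)\Delta_g}\tilde JG(\sigma_n),
\]
and we let $\cW^+[G](t)$ be the same sum restricted to $nP\le t$. Suppose that $G$ is supported in $|\sigma|\le w^{-2}$ and that $G$ and $G'$ are bounded in $\cS$. By Proposition \ref{echo} and the triangle inequality, these waves have the profiles $\sk*G$ and $(\mathbf 1_{[0,\infty)}\sk)*G$ on $|t|\le w^{-A}\tau$, for every $A$. The errors in the Riemann sums carry a factor $h$.

We now choose a free wave which produces the pump. Let
\begin{gather*}
G_1=\tfrac12(1-\partial_\sigma^2)\Psi+\tfrac\im2(1-\partial_\sigma)\cT(\Psi)+\tfrac\im4\cT(\Psi)(\cdot-T),\\
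G_0=\sum_{0\le q\le\log S}\big(-\tfrac14\delta_T-\tfrac14\delta_{-T}\big)^{*q}*G_1 .
\end{gather*}
Then $\int|G_0|_\mu\,\df\sigma\lesssim k^2$. Up to negligible errors, $\sk*G_0=\mathsf e*G_1=\Psi+(\mathbf 1_{[0,\infty)}\sk)*\im\cT(\Psi)$. Therefore
\begin{equation}\label{Uk}
U_k=\cW[G_0]+\cW^+[G],\qquad G=-\im\cT(\Psi)+z'+z,
\end{equation}
has the profile $\Psi+z+\tilde z(\cdot-T)$. We record three properties of $U_k$.
\begin{itemize}
\item Its spectrum lies in $[N/2,2N]$, and $U_k(0)$ does not depend on $\xi$.
\item The function $e^{-\im t\Delta_g}U_k(t)$ is piecewise constant. In $H^1$, its size and total variation are $O(k^C\fe)$.
\item Its jumps have $H^1$-norm $O(h\fe)$ and occur at the times $nP$ with $\sigma_n\in[-1,\Lambda+1]$.
\end{itemize}

We use finitely many levels $k_1\le k\le\bar k$. The top level $\bar k$ has no pump. There we take $\Lambda=5$ and $U_{\bar k}=\cW[G_0]$, with $G_1$ replaced by $\frac14(z'+z)(\cdot-T)$. Its profile is the echo $\tilde z(\cdot-T)$ alone. Given a finite sum $f$ of eigenfunctions, with spectrum below $N_{k_1}/2$, we put
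\[
U=U_0+\sum_{k=k_1}^{\bar k}U_k,\qquad U_0=e^{\im t\Delta_g}f .
\]

We call $[t_{k+1},t_k]$ \emph{stage} $k$, with the convention $t_{\bar k+1}=0$. During this stage, $U_k$ has the profile $\Psi+z$, and $U_{k+1}$ has the profile $\tilde z_{k+1}(\cdot-T_{k+1})$. We denote the corresponding pulse trains by $V$ and $\tilde V$. At the top level both are $0$. All other levels at a bounded distance from $k$ are negligible in $Y$ during this stage. By the choice of $T_{k+1}$, the train $\tilde V$ is negligible except when the slow time of level $k$ is $o(1)$. At those times $V=\sT[bv_0]$.

\subsection{The transfer between two levels}
We define $q_n\in\Sigma^{-\mu}$ for $|\sigma_n|\le1$ by
\[
\dual{q_n}\psi=\frac1{m^2h}\int_{I_n}\big\langle\partial_u\partial_{\bar u}F(V)\,|\tilde V|^2,\sT[\psi]\big\rangle\,\df t,
\]
and put $q_n=0$ otherwise. We regard sequences as step functions of $\sigma$. Solve \eqref{lin} with the additional source $-\im q$ and with $\zeta=0$ for $\sigma\le-2$, and set
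\[
\Phi^0_k(\xi_{k+1})=\Pi\big(e^{3\im\nu}\zeta(3)\big),\qquad\Phi_k=e^{(\Lambda_k-3)\cL}\Phi_k^0 .
\]
These are quadratic maps from $E$ to $E$, and $\Phi_k^0$ does not depend on $\Lambda_k$. Let
\[
\beta=\tfrac12b^{\alpha-2}w^2(m_{k+1}/m_k)^2\,\tau_{k+1}/\tau_k\in[b^{\alpha-2}w^6,b^{\alpha-2}w^4].
\]

\begin{Lemma}\label{kick}
After translating $v_1$, one can choose $v_0$ such that, for large $\mu$ and $k$,
\[
\int|q|_{-\mu}\,\df\sigma\lesssim\beta|\xi_{k+1}|^2,\qquad|\Phi_k^0(\xi_{k+1})|\eqsim\beta|\xi_{k+1}|^2 .
\]
\end{Lemma}

\begin{proof}
Since $P_k/P_{k+1}\in\N$, the interval $I_n$ meets exactly one pulse of $\tilde V$, and this pulse is centred at $nP$. Let $\tilde z$ be its profile. We use the variables $(s,X)$ of \eqref{galilei} at level $k$ and put $a=2s/w^2$. At time $s$, the measure $|\tilde V|^2\df x$ has mass $m_{k+1}^2\norm{\tilde z}_{L^2}^2$. It is centred at $X=a(\omega_\infty+o(1))$, and its moments of every order correspond to a width $O(w^{1/2}(1+|a|))$. It is integrated against $(mK^{3/2})^{\alpha-1}b^{\alpha-2}$ times
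\[
\tfrac{\alpha^2-1}4\Real\big(|e^{\im s\Delta}v_0|^{\alpha-3}\,e^{\im s\Delta}v_0\;\overline{e^{\im s\Delta}\psi}\big)(X).
\]
This function is Lipschitz and bounded by $C(1+|s|)^{-1}(1+|s|+|X|)^{-2}|\psi|_\mu$. Dominated convergence in $a$ shows that
\begin{gather*}
q_n=\tfrac12b^{\alpha-2}w^2(m_{k+1}/m_k)^2\big(\norm{\tilde z}_{L^2}^2\,\mathfrak q+o(1)|\tilde z|_\mu^2\big),\\
\dual{\mathfrak q}\psi=\tfrac{\alpha^2-1}4\Real\int_\R\big(|v_0|^{\alpha-3}v_0\bar\psi\big)(a\omega_\infty)\,\df a .
\end{gather*}
Summing over $n$, we obtain the first bound from \eqref{echosize}. We also obtain
\[
\Phi^0_k(\xi)=\beta\Big(\int\norm{\tilde z}_{L^2}^2\,\df\sigma\;\Pi\,\mathcal U(-\im\mathfrak q)+o(|\xi|^2)\Big).
\]
Here $\mathcal U$ is $e^{3\im\nu}$ times the propagator of \eqref{lin} from $0$ to $3$ for $b=0$. It is invertible on every $\Sigma^\mu$. So a coordinate of $\Pi\,\mathcal U(-\im\,\cdot)$ has the form $\dual\cdot{\psi_*}$ with $0\ne\psi_*\in\cS$. Translating $v_1$ translates $\psi_*$, and we may assume $\psi_*(0)\ne0$. Convolution with a Gaussian on the line $\R\omega_\infty$ is injective. Hence $\dual{\mathfrak q}{\psi_*}\ne0$ for a suitable centre and phase of $v_0$.
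\end{proof}

\section{A Priori Estimates}

This section is deterministic. Let $u\in C_w([0,t_k],H^1)$ with $u(0)=u_0:=U(0)$, and define
\[
Z(t)=u(t)-e^{\im t\Delta_g}u_0+\im\int_0^te^{\im(t-t')\Delta_g}F(u(t'))\,\df t',\qquad\fs_R=R^{-1}(1+t_kR)^{1/2}.
\]
We call $u$ \emph{$k$-regular} if, on $[0,t_k]$,
\begin{equation}\label{regular}
\sup_t\big(\en(u(t))-\en(u_0)\big)+\norm Z_{L^\infty H^1}+\Big(\sum_R\fs_R^{-2}\norm{Z_R}_{L^2L^6}^2\Big)^{1/2}\le N^{-c/4}.
\end{equation}
We assume this throughout the section. In particular, $\norm u_{L^\infty H^1}\lesssim1$. Constants may depend on $f$, but not on $\bar k$. Put $r=u-U$ and
\begin{gather*}
D_j=2\dual{\nabla u}{\nabla U_j}-\norm{\nabla U_j}_{L^2}^2,\qquad\cD(t)=\sum_j\big(D_j(0)-D_j(t)\big),\\
y(t)^2=\theta^4+\fe^{-2}\sup_{t'\le t}\cD(t').
\end{gather*}
Unlike $\norm r_{H^1}$, the function $\cD$ is continuous except at the jumps of $U$. This will allow continuity arguments.

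\begin{Lemma}\label{relen}
For $t\le t_k$ we have $\norm r_{L^\infty(0,t;H^1)}\lesssim y(t)\fe$.
\end{Lemma}

\begin{proof}
The $U_j$ have disjoint spectra and $r(0)=0$. Hence
\[
\norm{\nabla r(t)}_{L^2}^2=\cD(t)+\norm{\nabla u(t)}_{L^2}^2-\norm{\nabla u_0}_{L^2}^2 .
\]
By \eqref{regular} and the convexity of the potential energy, the last difference is at most $2N^{-c/4}+2\dual{F(u_0)}{u_0-u(t)}$. The function $u-Z-u_0$ is $O(t)$ in $H^{-1}$ and $O(1)$ in $H^1$, so it is $O(t^{a/2})$ in $H^{1-a}$.

If $\alpha<5$, then $F(u_0)\in H^{a-1}$ with $a=(5-\alpha)/2$. If $\alpha=5$, we use that $u_0$ is bounded in $H^{1+0.9\eps}$, which allows $a=4.5\eps$. In both cases $t_k^{a/2}\le N^{-2.1\eps}\ll\theta^4\fe^2$. Finally, $\norm r_{L^2}\lesssim N^{-c/4}$ by the same interpolation, because only the levels $j\ge k$ have jumps before $t_k$.
\end{proof}

For the rest of the section, we fix $t$ in stage $k$, write $y=y(t)$ and assume that
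\begin{equation}\label{boot}
y\le\theta/w^2 .
\end{equation}
Norms are taken on $[0,t]$. For $R\le N$, it follows that $\norm{u_{>R}}_{H^1}\lesssim\eta_R:=k^CR^{-\eps}$.

\subsection{Estimates for weak solutions}

\begin{Lemma}\label{weakstr}
For all $R$ and for $v\in\{u,r\}$,
\begin{equation}\label{L2L6}
\norm{v_R}_{L^2L^6}\lesssim\fs_R\big(\norm{v_R}_{L^\infty H^1}+N^{-6\eps/5}\big),\qquad\norm{F(u)_R}_{L^\infty L^2}\lesssim\frac{N^{2c/3}}R+RN^{-5\eps/4}.
\end{equation}
For $R\le N$ and $\Gamma_R=w^{-C}(R/N)^{3\eps}$,
\begin{equation}\label{low}
\norm{u_{\le R}}^{\alpha-1}_{L^{\alpha-1}L^\infty}\lesssim\Gamma_R,\qquad\norm{u_{>R}}^p_{L^p_{t,x}}\lesssim\Gamma_R\frac{\eta_R^2}{R^2},\qquad\norm{\nabla F(u_{\le R})}_{L^1L^2}\lesssim\Gamma_R\eta_R .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1.} We split $u$ at the frequency $N^{c/3}$. By the Bernstein and Sobolev inequalities, $|u|^{\alpha-1}+|u_{\le R}|^{\alpha-1}$ is bounded by $CN^{2c/3}$ plus a function whose $L^{3/2}$-norm is at most $k^CN^{-c(1-c)/3}\le\delta_N:=N^{-5\eps/4}$. Put
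\[
a_R=\norm{u_{>R}}_{L^2L^6}+R^{-1}\norm{\nabla u_{\le R}}_{L^2L^6}<\infty .
\]
Then $F(u)-F(u_{\le R})$ and $R^{-1}\nabla F(u_{\le R})$ are sums of a term which is $O(N^{2c/3}/R)$ in $L^\infty L^2$ and a term which is $O(\delta_Na_R)$ in $L^2L^{6/5}$ and $O(\delta_N)$ in $L^\infty L^{6/5}$. This gives the second bound in \eqref{L2L6}.

We apply \eqref{str} to $(u-Z)_{R'}$ for $R'\ge R$, on intervals of length $\min\{t,1/R'\}$. We sum the squares over the intervals and over $R'$, using \eqref{regular}, the Littlewood--Paley inequality in $L^{6/5}$ and $t_kN^{2c/3}=N^{-c/3+o(1)}$. The result is $\sum_{R'\ge R}\norm{u_{R'}}^2_{L^2L^6}\lesssim(\fs_R+\delta_Na_R)^2$. Therefore
\[
Ra_R\lesssim\sum_{R'\le R}\big(R'\fs_{R'}+\delta_NR'a_{R'}\big).
\]
The sequence $R\fs_R$ is bounded for the $O(\log N)$ values $R\le1/t_k$ and grows geometrically afterwards. The discrete Gronwall inequality gives $a_R\lesssim\fs_R\log N$. Inserting this in the estimate for the single block $R'=R$ proves \eqref{L2L6} for $u$. The same argument applies to $r$. Indeed, an interval of length $1/R$ contains $O(1)$ jumps of $U_R$, and their $H^1$-norms are $O(h\fe)$.

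\emph{Step 2.} The first two bounds in \eqref{low} follow by summing \eqref{interp}. We have $t_kR^{c_0}\eta_R^{\alpha-1}\lesssim w^{-C}(R/N)^c$. If $\alpha<5$, the minimum in \eqref{interp} is at most $t_k^{(1-c_0)/2}\le N^{-3\eps}$. If $\alpha=5$, we use $t_kR^2\le N^{-3\eps}$ for $R\le N^{3/7}$, and $R^{-4\eps}\le(R/N)^{3\eps}$ otherwise. For blocks above $N$ we take $\eta=\eta_N$.

For the third bound we telescope, using
\[
|\nabla F(u_{\le R})-\nabla F(u_{\le R/2})|\lesssim\big(|u_{\le R}|+|u_{\le R/2}|+R^{-1}|\nabla u_{\le R/2}|\big)^{\alpha-1}\big(|\nabla u_R|+R|u_R|\big).
\]
The right side is $O(\Gamma_R\eta_R)$ in $L^1L^2$, and this bound grows geometrically in $R$.
\end{proof}

The low frequencies of $u$ are much larger than $m$ in $L^2$. The next lemma shows that they do not act on level $k$.

\begin{Lemma}\label{discard}
For every $A$ there is a dyadic $N_-\in[w^{C(A)}N,w^{2A}N]$ such that
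\[
\Big|\int_0^t\dual{F(u)-F(u_{>N_-})}\phi\,\df t'\Big|\le w^Am^2
\]
for all $\phi$ with spectrum above $w^AN$ and $m^{-1}\norm\phi_{L^\infty L^2}+\norm\phi_Y\le w^{-A}$.
\end{Lemma}

\begin{proof}
Let $N_-\ll R\eqsim w^{A'}N$. Write $u=u^1+u^2+u^3$ with $u^1=u_{\le N_-}$ and $u^3=u_{>R}$. The third bound in \eqref{low} holds for $u^2$ too, with the same proof. So $F(u^1+u^2)$ and $F(u^2)$ contribute $O(w^{2\eps A'-2A-C}m^2)$. We fix $A'$ large. The remaining term satisfies
\[
|F(u)-F(u^1+u^2)-F(u^2+u^3)+F(u^2)|\lesssim|u^1|\big(|u^1|+|u^2|\big)^{\alpha-2}|u^3|+|u^1||u^3|^{\alpha-1}.
\]
In the first summand, we estimate $u^1,u^2$ in $L^{\alpha-1}L^\infty$ and $u^3,\phi$ in $L^\infty L^2$. For the second, we write
\[
|u^1||u^3|^{\alpha-1}|\phi|=\big(|u^1|^{\alpha-1}|u^3||\phi|\big)^{\frac1{\alpha-1}}\big(|u^3|^\alpha|\phi|\big)^{\frac{\alpha-2}{\alpha-1}} .
\]
By \eqref{low}, both contributions are $O(\Gamma_{N_-}^{1/(\alpha-1)}w^{-C(A,A')}m^2)$. It remains to take $N_-/N$ comparable to a large power of $w$.
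\end{proof}

We fix an integer $d$ which is large in terms of $A_2$, then $A$ large in terms of $d$, and then $N_-$ by Lemma \ref{discard}. The index $\mu$ is chosen last, so that all negligible terms below are $O(\theta^3)$. We put
\[
\rho=r_{>N_-},\qquad\zeta_n=m^{-1}J^*\big(\chi\rho(nP)\big).
\]
Then $\zeta_n-m^{-1}\tilde J^*r(nP)$ is negligible in $\Sigma^{-\mu}$. By Lemma \ref{relen} and the Sobolev inequality,
\begin{equation}\label{zeta}
\norm{(\omega_k+wD)\zeta_n}_{L^2}+w\sup_s\norm{e^{\im s\Delta}\zeta_n}_{L^6}\lesssim y .
\end{equation}
During each pulse, $\rho$ is close to a Euclidean free wave:
\begin{equation}\label{eucl}
\sup_{t'\in I_n\cap[0,t]}\norm{\chi\rho(t')-me^{\im(t'-nP)\Delta}J\zeta_n}_{L^2}\le mN^{-\eps/8+o(1)}.
\end{equation}
Indeed, the frequencies above $N^{1+\eps/8}$ are controlled by Lemma \ref{relen}. For the others we use Duhamel's formula, $|I_n|=N^{-2+o(1)}$ and \eqref{L2L6}. The term $Z$ contributes $N^{-c/4}/N_-$, and the jumps contribute $O(hm)$. The commutator $[\Delta_g,\chi]$ contributes $O(|I_n|)$.

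\subsection{The nonlinear term}

\begin{Lemma}\label{expand}
Let $\phi$ have its spectrum in $[N_j/2,2N_j]$ and satisfy $m^{-1}\norm\phi_{L^\infty L^2}+\norm\phi_Y\lesssim w^{-C}$. Put
\[
\mathcal I=m^{-2}\int_{t_{k+1}}^t\dual{F(u)}\phi\,\df t' .
\]
\begin{itemize}
\item[a)] Let $j=k$, and let $\phi$ have a profile $(\psi_n)$ with $|\psi_n|_\mu\lesssim1$. With $\Theta_n=(\Psi+z)(\sigma_n)$,
\begin{align*}
\mathcal I={}&h\sum_{t_{k+1}\le nP\le t}\big\langle\cT(\Theta_n)+\cT'(\Theta_n)\zeta_n+\tfrac12\cT''(\Theta_n)(\zeta_n,\zeta_n)+q_n,\psi_n\big\rangle\\
&+O\Big(w^{-C}\big(\theta^{2+\delta_0}+b^{\alpha-2}\theta y\sup_{|\sigma_n|\le1}|\psi_n|_\mu\big)\Big).
\end{align*}
\item[b)] If $j=k+1$ and $\phi=\im N_{k+1}^{-2}\Delta_gU_{k+1}$, then $|\mathcal I|\lesssim w^{-C}(\theta^{2+\delta_0}+b^{\alpha-1}\theta^2)$.
\end{itemize}
\end{Lemma}

\begin{proof}
\emph{Step 1.} Let $\phi^0$ be the pulse train of $\phi$. By Lemma \ref{discard}, we may replace $u$ by $u_{>N_-}$. The $Y$-norms of $u_{>N_-}$ and $\rho$ are $O(w^{-C(A)})$. During stage $k$, the function $u_{>N_-}-V-\tilde V-\rho$ is negligible in $Y$. Indeed, only boundedly many lower levels are present, each level $j\notin\{k,k+1\}$ at a bounded distance is negligible, and by \eqref{interp} the levels above $k+d'$ contribute $O(w^{d'/p-C})$ for every $d'$. By H\"older's inequality, it remains to evaluate
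\[
m^{-2}\int\dual{F(V+X)}{\phi^0}\,\df t',\qquad X=\tilde V+\rho .
\]

\emph{Step 2.} We use two estimates whose constants do not depend on $A$. First,
\begin{equation}\label{pure}
\Big|\int\dual{F(\rho)}\phi\,\df t'\Big|\lesssim w^{-C}y^\alpha m^2 .
\end{equation}
To see this, note that $\norm{\rho_{\le N}}_{L^{\alpha-1}L^\infty}+\norm{\rho_{>N}}_Y\lesssim w^{-C}y$ by \eqref{interp} and \eqref{L2L6}. We estimate $\nabla F(\rho_{\le N})$ in $L^1L^2$. The rest of $F(\rho)$ is bounded by $C|\rho_{\le N}|^{\alpha-1}|\rho_{>N}|+C|\rho_{>N}|^\alpha$, and H\"older's inequality applies.

Second, let $2\le a\le p$. For a pulse train of level $k$ or $k+1$,
\begin{equation}\label{local}
\iint|\sT[\psi]|^a|v|^{p-a}\lesssim w^{-C}m^2\sup_n|\psi_n|_\mu^a\,\big(\norm v_{L^\infty L^6}/\fe\big)^{p-a}.
\end{equation}
This follows from \eqref{galilei} and H\"older's inequality in space. The norm of $|e^{\im s\Delta}\psi|^a$ which appears decays like $|s|^{-(a-1)-c_0}$, and this is integrable. Products of several pulse trains are handled by H\"older's inequality. We have $\norm\rho_{L^\infty L^6}\lesssim y\fe$ and $\norm{\tilde V}_{L^\infty L^6}\lesssim\theta\fe$.

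\emph{ad a).} Distinguishing the cases $|X|\le|V|/2$ and $|X|>|V|/2$, we find
\begin{align*}
F(V+X)={}&F(V)+F'(V)X+\tfrac12F''(V)(X,X)+F(\rho)\\
&+O\big(|V|^{\alpha-2-\delta_0}|X|^{2+\delta_0}+(|V|+|\tilde V|)(|\tilde V|+|\rho|)^{\alpha-1}\big).
\end{align*}
By \eqref{boot}, \eqref{pure} and \eqref{local}, the last two terms contribute $O(w^{-C}\theta^{2+\delta_0})$.

In the terms containing $\tilde V$, we may assume $V=\sT[bv_0]$. Since $e^{\im s\Delta}v_0$ is the exponential of a quadratic polynomial in space, the coefficients $F(V)$, $F'(V)$ and $F''(V)$ are smooth in the rescaled variable of \eqref{galilei}, apart from their carrier phases. Up to negligible errors, their frequencies are therefore $O(N)$. On the other hand, $\tilde V$ and $\tilde V^2$ have frequency at least $N/(2w)$. So the terms with $\tilde V$, $\tilde V^2$ and their conjugates, and without $\rho$, are negligible. The term with $|\tilde V|^2$ gives $q_n$. By \eqref{local}, the mixed term $F''(V)(\tilde V,\rho)$ gives the second error in the statement.

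In the remaining terms we use \eqref{eucl} and change variables by \eqref{galilei}. This produces the factor $m^2h$ and the integrals defining $\cT$, $\cT'$ and $\cT''$, restricted to $|s|\le S$. By \eqref{zeta}, the tails $|s|>S$ are negligible. So are incomplete pulses at the ends of the interval.

\emph{ad b).} Here $\phi^0$ has size $\theta$, and again we may assume $V=\sT[bv_0]$. We use
\[
F(V+X)=F(V)+F(\rho)+O\big(|V|^{\alpha-1}|X|+(|V|+|\tilde V|)(|\tilde V|+|\rho|)^{\alpha-1}\big).
\]
The term $F(V)$ is negligible by the separation of frequencies. The others are covered by \eqref{pure} and \eqref{local}.
\end{proof}

\begin{Prop}\label{apriori}
Assume \eqref{regular} and \eqref{boot}.
\begin{itemize}
\item[a)] Let $\xi_k=0$, and let the slow time $\sigma$ of $t$ lie in $[-1,\Lambda+1]$. Then, in $\Sigma^{-\mu}$,
\[
\zeta(\sigma)=-\im\int_{-\infty}^\sigma e^{\sigma'-\sigma}\big(\cT'(\Psi)\zeta+q\big)\,\df\sigma'+O\big(w^{-C}(y^2+b^{\alpha-2}\theta y+\theta^{2+\delta_0})\big).
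\]
\item[b)] Let $|\xi_k|\lesssim\theta$ and $e^{-\gamma\Lambda}\le\theta$. For every $\delta>0$,
\[
y(t)^2\le y(t_{k+1})^2+Cw^{-C}\big(b^{\alpha-1}\theta^2+\theta^{2+\delta_0}\big)+\int\big(\delta y^2+C_\delta|\zeta|_{-\mu}^2\big)\,\df\sigma' .
\]
The integral is taken over the slow times in $[-1,\Lambda+1]$ before $t$. For $k=\bar k$, the estimate holds without the integral and without the condition on $\Lambda$.
\end{itemize}
\end{Prop}

\begin{proof}
\emph{ad a).} Let $|\psi|_\mu\le1$ and $\phi(t')=me^{\im(t'-nP)\Delta_g}\tilde J\psi$. Since $r(0)=0$,
\[
\dual r\phi(nP)=\dual Z\phi(nP)+\int_0^{nP}\dual{F(u)}{\im\phi}\,\df t'-mh\sum_{n'\le n}\dual{\tilde JG(\sigma_{n'})}{\phi(n'P)} .
\]
After division by $m^2$, the first term on the right is negligible. By Proposition \ref{echo}, $\phi$ has the profile $e^{\sigma'-\sigma_n}\psi$ on $[0,nP]$. In particular, it is negligible in $Y$ on $[0,t_{k+1}]$, and Lemma \ref{discard} disposes of this interval. On the rest we use Lemma \ref{expand} a). The term $\cT(\Psi)$ cancels the sum, because $G=-\im\cT(\Psi)$. By \eqref{zeta}, the term with $\cT''$ is $O(w^{-2}y^2)$.

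\emph{ad b).} We estimate the increment of each $-D_j$ over $[t_{k+1},t]$. For $j>k+d$ we use $|D_j|\lesssim j^C\fe\fe_j$. The sum over these $j$ is $O(\theta^3\fe^2)$. For $j\le k+d$, the contribution of $Z$ is bounded by $\norm Z_{L^\infty H^1}$ times the size and variation of $e^{-\im t\Delta_g}U_j$, by summation by parts. It is negligible compared with $\fe^2$. Apart from it, the increment is
\begin{equation}\label{incr}
2\int_{t_{k+1}}^t\dual{F(u)}{\im\Delta_gU_j}\,\df t',
\end{equation}
plus the contribution of the jumps if $j=k$.

For $j=0$, \eqref{incr} is $O(t_k)$. For $k_1\le j<k-d$, we split $F(u)$ at a frequency $R\eqsim N_j$ as in the proof of \eqref{pure}. By \eqref{low}, and \eqref{interp} for $U_j$, we get the bound $\Gamma_R\eta_R^2\lesssim w^{-C}(N_j/N)^\eps\fe^2$. The sum is again $O(\theta^3\fe^2)$. For $|j-k|\le d$ and $j\notin\{k,k+1\}$, the wave $N^{-2}\Delta_gU_j$ is negligible in $Y$, and Lemma \ref{discard} gives the same bound. The level $k+1$ is covered by Lemma \ref{expand} b).

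Let $j=k$. The jump at $nP$ contributes $-2\fe^2h(\dual{\zeta_n}{\Omega G(\sigma_n)}+O(w^\infty))$. We apply Lemma \ref{expand} a) with $\psi_n=-\im\Omega\Theta_n$. This is $O(b)$ for $|\sigma_n|\le1$, so the error and the terms $q_n$ are acceptable. By \eqref{noether}, the rest of the increment is $2\fe^2$ times
\[
h\sum_n\Big(\dual{-\im\cT(\Theta_n)-G(\sigma_n)}{\Omega\zeta_n}-\tfrac12\dual{\cT''(\Theta_n)(\zeta_n,\zeta_n)}{\im\Omega\Theta_n}\Big).
\]
The signal solves \eqref{lin} except on $[3,4]$, where it is $O(k^C\theta^2)$. Hence $\im\cT(\Theta_n)+G(\sigma_n)$ is $O(k^C\theta^2)$ in $H^1(\R^3)$, and the first term contributes $O(k^C\theta^2y)$ by \eqref{zeta}. In the second term we replace $\Theta_n$ by $\Psi(\sigma_n)$, at the cost $O(w^{-C}\theta y^2)$. Then we apply Lemma \ref{form}.
\end{proof}

\section{Construction of Two Martingale Solutions}

\subsection{The parameters}
Given $\bar k$, we choose $\xi^*_{\bar k}\in E$ with $|\xi^*_{\bar k}|=\theta_{\bar k}$. For $k<\bar k$, in decreasing order, let $\Lambda_k\ge5$ be the least integer for which $\xi^*_k:=\Phi_k(\xi_{k+1}^*)$ has norm at least $\theta_k$. By Lemma \ref{kick} and \eqref{split},
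\begin{equation}\label{param}
|\xi_k^*|\eqsim\theta_k,\qquad\Lambda_k\lesssim k^2,\qquad k^{-C}\theta_k\lesssim\beta\theta_{k+1}^2e^{\gamma\Lambda_k}\lesssim k^C\theta_k,
\end{equation}
uniformly in $\bar k$. In particular, $e^{-\gamma\Lambda}\le\theta$. Since $\Phi_k$ is quadratic,
\begin{equation}\label{lip}
|\Phi_k(\xi)-\Phi_k(\xi')|/\theta_k\lesssim k^C|\xi-\xi'|/\theta_{k+1}\qquad\text{for }|\xi|,|\xi'|\lesssim\theta_{k+1}.
\end{equation}
With these $\Lambda_k$ we get two data $U(0)$. We call the one with $\xi_{\bar k}=\xi^*_{\bar k}$ \emph{seeded} and the one with $\xi_{\bar k}=0$ \emph{unseeded}. The vectors $\xi_k$ for $k<\bar k$ do not affect the data. We will choose them in terms of $u$.

\subsection{The cascade}

\begin{Prop}\label{step}
Let $A_1$, then $A_2$, and then $k$ be sufficiently large, with $k<\bar k$. Let $u$ be $k$-regular. Suppose that $|\xi_j|\le2|\xi_j^*|$ for $j>k$ and that $\cD\le(\fj_{k+1}\fe_{k+1})^2$ on $[0,t_{k+1}]$. Put
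\[
\xi_k=\Pi\big(e^{\im\nu\Lambda}\zeta^0(\Lambda)\big),
\]
where $\zeta^0$ is the function $\zeta$ obtained with the parameter $0$ at level $k$. Then $|\xi_k-\Phi_k(\xi_{k+1})|\le w\theta$. With the parameter $\xi_k$, we have $\cD\le(\fj\fe)^2$ on $[0,t_k]$.
\end{Prop}

\begin{proof}
We take $A_1$ so large that $b^{1/2}$ absorbs the factors $w^{-C}$ in Proposition \ref{apriori}, with $w^{20}$ to spare. We then take $A_2$ so large that $\theta^{\delta_0}$ and $\theta^{1-\gamma'/\gamma}$ are at most $b^{3\alpha}$. In Proposition \ref{apriori} b), we choose $\delta$ such that $e^{\delta(\Lambda+2)}\le w^{-\eps}$. By assumption, $y(t_{k+1})^2\le w^{2\eps-o(1)}\fj^2$. As long as \eqref{boot} holds, Gronwall's lemma gives
\begin{equation}\label{gron}
y^2\le w^{\eps/2}\fj^2+Cw^{-\eps}\int|\zeta|^2_{-\mu}\,\df\sigma' .
\end{equation}

\emph{Step 1: The parameter $0$.} Let $a(\sigma)=\beta\theta^2e^{\gamma\sigma}$. By \eqref{param}, $a(\Lambda)=\theta w^{o(1)}$. We claim that
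\begin{equation}\label{boot2}
y\le(\fj+a(\sigma))/w\qquad\text{for }\sigma\le\Lambda+1 .
\end{equation}
This implies \eqref{boot}. Suppose that it holds up to some time. Let $\mathrm{err}(\sigma)$ be the error in Proposition \ref{apriori} a). We have
\[
\fj^2+b^{\alpha-2}\theta\fj+\theta^{2+\delta_0}\lesssim b^{1/2}\cdot b^{\alpha-2}\theta^2,\qquad a^2+\theta a\le w^{-1}\theta a .
\]
Therefore, for $\sigma\ge-1$,
\begin{equation}\label{err}
|\mathrm{err}(\sigma)|_{-\mu}\lesssim\min\{w^2a(\sigma),\,w^{-C}\theta^2\}.
\end{equation}
The function $\zeta^0-\mathrm{err}$ solves \eqref{lin} with the source $-\im q-\im\cT'(\Psi)\mathrm{err}$. By \eqref{split} and Lemma \ref{kick}, $|\zeta^0(\sigma)|_{-\mu}\le w^{-o(1)}a(\sigma)$. Then \eqref{gron} improves \eqref{boot2} by a factor $w^{1/2}$. Since $y$ is continuous up to negligible jumps, the claim follows. The same equation and the first bound in \eqref{err} give $|\xi_k-\Phi_k(\xi_{k+1})|\lesssim k^Cw^2a(\Lambda)\ll w\theta$.

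\emph{Step 2: The parameter $\xi_k$.} Let $z$ be the signal belonging to $\xi_k$. We estimate $\zeta^0-z$ using the second bound in \eqref{err}. For $\sigma\le4$, both functions are $O(w^{-C}\theta^2)$. On $[4,\Lambda]$ we consider $e^{\im\nu\sigma}(\zeta^0-z)$. Its component in $E$ vanishes at $\Lambda$. Solving backwards, we find that this component is $O(w^{-C}\theta^2)$. We solve forwards for the other component. By \eqref{split} and \eqref{param}, it is bounded by
\[
Cw^{-C}\theta^2e^{\gamma'\Lambda}\lesssim w^{-C}\beta^{-1}\theta e^{-(\gamma-\gamma')\Lambda}\le w^{-C}\beta^{-1}\theta^{2-\gamma'/\gamma}\le w\fj .
\]
The last ramp costs a constant factor. Hence $|\zeta^0-z|_{-\mu}\lesssim w\fj$ on $[-1,\Lambda+1]$.

Changing the parameter from $0$ to $\xi_k$ subtracts $\cW^+[z'+z]$ from $r$. This wave vanishes before $t_{k+1}$ and has the profile $z$ during stage $k$. So the new $\zeta$ equals $\zeta^0-z$ up to a negligible error in $L^2(\df\sigma,\Sigma^{-\mu})$. Now \eqref{gron} and a second continuity argument give $y\le\fj$ up to the time $t_k$.
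\end{proof}

\begin{Corollary}\label{separate}
Let $k_1$ be large and $k_1\le k<\bar k$. There is a Lipschitz functional $\mathcal O_k$ on $C([0,t_k],H^{-1})$, depending on $\bar k$ only through $\Lambda_k$, with the following property. If $u$ is $j$-regular for $k\le j\le\bar k$, then $\mathcal O_k(u)\ge3/4$ for the seeded datum and $\mathcal O_k(u)\le1/4$ for the unseeded datum.
\end{Corollary}

\begin{proof}
At the top level, Proposition \ref{apriori} b) and continuity give $\cD\le(\fj_{\bar k}\fe_{\bar k})^2$ on $[0,t_{\bar k}]$. We apply Proposition \ref{step} to $j=\bar k-1,\dots,k$. Let $x_j=|\xi_j-\xi_j^*|/\theta_j$ in the seeded case, and $x_j=|\xi_j|/\theta_j$ in the unseeded case. Then $x_{\bar k}=0$, and \eqref{lip} gives $x_j\le j^Cx_{j+1}+w_j$. Hence
\[
x_j\le\sum_{i\ge j}(i!)^Ce^{-i^2}\le\tfrac18,
\]
which also justifies each step of the induction. Let $nP$ be the time at which $\zeta^0(\Lambda)$ is evaluated, and let $U_k^0$ be the wave \eqref{Uk} for $\xi=0$. The functional
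\[
\mathcal O_k(u)=(m\theta)^{-1}\big|\Pi\big(e^{\im\nu\Lambda}\tilde J^*(u-U_k^0)(nP)\big)\big|
\]
equals $|\xi_k|/\theta+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
\emph{Step 1: The data.} Let $g$ be the metric from Proposition \ref{echo}. Fix $f$ and a large $k_1$. For each $k$, the integer $\Lambda_k$ takes only finitely many values as $\bar k$ varies. Along a diagonal subsequence $\bar k\to\infty$, each $\Lambda_k$ is eventually constant. Since $\norm{U_k(0)}_{H^1}\lesssim k^CN_k^{-\eps}$, the seeded and the unseeded data converge in $H^s$, $s<1+\eps$, to the same limit
\[
u_0=f+\sum_{k\ge k_1}U_k(0).
\]
As $f$ is arbitrary and $k_1$ can be arbitrarily large, these limits are dense in $H^1$. They do not depend on the noise.

\emph{Step 2: Regularity of the paths.} For each of the approximating data, let $u$ be the solution from Proposition \ref{existence}. Then
\[
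Z(t)=-\im\sum_i\int_0^te^{\im(t-t')\Delta_g}B_iu\,\df W_i-\frac12\sum_i\int_0^te^{\im(t-t')\Delta_g}B_i^2u\,\df t' .
\]
By Doob's inequality, $\E\norm Z^2_{L^\infty(0,t_k;H^1)}\lesssim t_k$. As in \cite{BM}, we use that $L^6$ has martingale type $2$. By Fubini's theorem and \eqref{str}, the stochastic integral contributes to $\E\norm{Z_R}^2_{L^2(0,t_k;L^6)}$ at most
\[
C\,\E\int_0^{t_k}\sum_i\norm{e^{\im(\cdot-t')\Delta_g}(B_iu(t'))_R}^2_{L^2(0,t_k;L^6)}\,\df t'\lesssim\fs_R^2\,\E\int_0^{t_k}\sum_i\norm{(B_iu)_R}_{H^1}^2\,\df t' .
\]
The drift is estimated by Minkowski's inequality. Together with \eqref{enineq}, this shows that the left side of \eqref{regular} has expectation $O(t_k^{1/2})$. Hence $u$ is $j$-regular for all $j\ge k$ with probability at least $1-CN_k^{-c/5}$, uniformly in $\bar k$.

\emph{Step 3: The limit.} By Proposition \ref{existence}, the laws of the seeded and the unseeded solutions converge along a subsequence. The limits $\mathbb P_1$ and $\mathbb P_0$ are laws of martingale solutions with datum $u_0$. The sets $\{\mathcal O_k\ge3/4\}$ and $\{\mathcal O_k\le1/4\}$ are closed. By Corollary \ref{separate} and the Portmanteau theorem,
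\[
\mathbb P_1(\mathcal O_k<3/4)+\mathbb P_0(\mathcal O_k>1/4)\lesssim N_k^{-c/5}
\]
for all large $k$. By the Borel--Cantelli lemma, the event $\{\liminf_k\mathcal O_k\ge3/4\}$ has probability $1$ under $\mathbb P_1$ and $0$ under $\mathbb P_0$. Since $t_k\to0$, it depends only on the restriction of the path to $[0,t]$, for any $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Det}]
Part a) follows from the preceding proof and the last assertion of Proposition \ref{existence}. For b), take the seeded and the unseeded data. They are finite sums of eigenfunctions. A weak solution on $[0,t]$ with the energy inequality has $Z=0$, so it is $j$-regular whenever $t_j\le t$. Fix $k\ge k_1$ with $t_k\le t$. By Corollary \ref{separate}, the values of the Lipschitz functional $\mathcal O_k$ on the two solutions differ by at least $1/2$ for all large $\bar k$ in the subsequence.
\end{proof}

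\appendix

\section{Auxiliary Results on the Resonant Operator}

\begin{proof}[Proof of Lemma \ref{unstable}]
\emph{Step 1.} By symmetry and homogeneity, we may take $v=e^{-|x|^2/4}$. Then $Hv=\frac32v$. The lens transform with $s=\tan\vartheta$ gives
\[
\cT(\psi)=\int_{-\pi/2}^{\pi/2}e^{\im\vartheta H}F(e^{-\im\vartheta H}\psi)\,\df\varrho,\qquad\df\varrho=(\cos\vartheta)^{3p/2-5}\,\df\vartheta .
\]
In particular, $\cT(v)\in\cS$. With $W=v^{\alpha-1}$, we have $\cT'(v)\zeta=\cA\zeta+\cB\bar\zeta$, where
\[
\cA=\frac{\alpha+1}2\int e^{\im\vartheta H}We^{-\im\vartheta H}\,\df\varrho,\qquad\cB=\frac{\alpha-1}2\int e^{-3\im\vartheta}e^{\im\vartheta H}We^{\im\vartheta H}\,\df\varrho .
\]
Both operators are bounded on every $\Sigma^\mu$, are selfadjoint and commute with complex conjugation. The operator $\cA$ is positive and injective, and $\dual{\cB v}v>0$.

By \cite{KT}, the $n$-th spectral projection of $H$ has norm $O(n^{-1/8})$ from $L^2(\R^3)$ to $L^4(\R^3)$. Orthogonality in $\vartheta$ gives $\int_{-\pi}^\pi\norm{W^{1/2}e^{-\im\vartheta H}\psi}_{L^2}^2\,\df\vartheta\lesssim|\psi|^2_{-1/4}$. Hence $\cA$ and $\cB$ map $L^2$ to $\Sigma^{1/4}$. By interpolation, they map $\Sigma^\mu$ to $\Sigma^{\mu+1/8}$ for every $\mu$. In particular, they are compact.

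\emph{Step 2.} For $\nu\in\mathbb C$, let
\[
\mathcal K(\nu)=\begin{pmatrix}\cA-2\nu&\cB\\-\cB&-\cA\end{pmatrix},\qquad\mathsf g(\nu)=\max\{\Ima\lambda:\lambda\in\operatorname{spec}\mathcal K(\nu)\}.
\]
For real $\nu$, the complexification of $\im\nu-\im\cT'(v)$ is $-\im(\mathcal K(\nu)+\nu)$. The number $\mathsf g(\nu)$ is the logarithm of the spectral radius of $e^{-\im\mathcal K(\nu)}$. By Vesentini's theorem \cite{Vesentini}, the logarithm of the spectral radius of a holomorphic family is subharmonic. The numerical range shows that $\mathsf g\le\norm\cB$ for $\Ima\nu\ge0$. So if $\mathsf g\le0$ on $\R$, then $\mathsf g\le0$ in the upper half plane, by the Phragm\'en--Lindel\"of principle.

We show that this is false. Since $\cA$ is compact and injective, $\cB$ does not vanish on the eigenspace of some eigenvalue $a>0$ of $\cA$. Let $\Pi_a$ be the projection onto this finite-dimensional space. For $\nu=\im R$ with $R$ large and $\lambda$ near $-a$, the eigenvalue problem reduces to
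\[
\big(-\cA+\cB(\cA-2\im R-\lambda)^{-1}\cB\big)\psi=\lambda\psi .
\]
The operator on the left is $-\cA+\frac\im{2R}\cB^2+O(R^{-2})$. By first order perturbation theory, there is an eigenvalue $\lambda=-a+\frac\im{2R}a'+o(1/R)$, where $a'>0$ is the largest eigenvalue of $\Pi_a\cB^2\Pi_a$. Thus $\mathsf g(\im R)>0$.

Consequently, $\mathsf g(\nu_0)>0$ for some real $\nu_0$. We take $v_1=Rv$ and $\nu=R^{\alpha-1}\nu_0$, with $R^{\alpha-1}\mathsf g(\nu_0)>1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{form}]
We may assume that $\Psi=v$ and $\zeta\in\cS$. Put $\zeta^\sharp=(\omega_k+wD)\zeta$, $u=e^{\im s\Delta}\zeta$ and $u^\sharp=e^{\im s\Delta}\zeta^\sharp$. The Sobolev inequality for $e^{\im\omega_k\cdot x/w}u$ gives $w\norm u_{L^\infty L^6}\lesssim\norm{\zeta^\sharp}_{L^2}$. Write $F'(e^{\im s\Delta}v)u=V_1u+V_2\bar u$ with $V_1$ real. By \eqref{noether}, we have to estimate
\[
\int_\R\big\langle V_1u^\sharp+w(DV_1)u-V_2\overline{u^\sharp}+V_3\bar u,\ \im u^\sharp\big\rangle\,\df s,\qquad V_3=2\omega_kV_2+wDV_2 .
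\]
The first term vanishes. Let $G$ be one of $DV_1$, $V_2$, $DV_2$. These functions and their $s$-derivatives lie in $L^1L^\infty\cap L^1L^3$, and $G$ can be approximated there by bounded functions with compact support. By local smoothing, $e^{\im s\Delta}$ is compact from $L^2(\R^3)$ to $L^2_{\mathrm{loc}}(\R^4)$. So $\zeta^\sharp\mapsto Gu^\sharp$ is compact from $L^2$ to $L^1L^2\cap L^1L^{6/5}$. For every $\delta>0$, it follows that
\[
\norm{Gu^\sharp}_{L^1L^2\cap L^1L^{6/5}}\le\delta\norm{\zeta^\sharp}_{L^2}+C|\zeta^\sharp|_{-\mu-1}\le\delta\norm{\zeta^\sharp}_{L^2}+C'|\zeta|_{-\mu}.
\]
This handles the second and third terms. In the fourth, we split $u=u_1+u_2$ smoothly, with frequencies $|\xi|\le1/(2w)$ and $|\xi|\ge1/(4w)$, respectively. Since $\norm{u_1}_{L^\infty L^2}\lesssim\norm{\zeta^\sharp}_{L^2}$, the same bound handles $u_1$.

The time frequencies of the product $u_2u^\sharp$ are at most $-1/(16w^2)$. So only the part of $V_3$ with time frequencies of this size contributes. Its norm in $L^1L^3$ is $O(w^2\norm{\partial_sV_3}_{L^1L^3})$. The contribution of $u_2$ is therefore at most
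\[
Cw^2\norm{u_2}_{L^\infty L^6}\norm{u^\sharp}_{L^\infty L^2}\lesssim w\norm{\zeta^\sharp}_{L^2}^2.\qedhere
\]
\end{proof}

\end{document}
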